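\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cN{\mathcal N}
\def\fI{\mathfrak i}
\def\ep{\epsilon}
\def\la{\lambda}
\def\om{\omega}
\def\La{\Lambda}
\def\Si{\Sigma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}

\title[Quadrics without real points and sums of squares]
{Quadrics without real points\\ and sums of squares of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

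\begin{document}

\begin{abstract}
A nonnegative rational function of $N$ real variables is a sum of $2^N$ squares, by a theorem of Pfister. The lower bound $N+2$ for the number of squares required dates from 1971. We raise it to $N+2^{\lfloor\log_2N\rfloor}$, which is larger for every $N\ge4$. For each power of two~$n$, we write down a function of $n$ variables that needs at least $2n$ squares. The proof combines a known parity constraint on maps to quadrics without real points with a degeneration at the prime~$3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Let $K$ be a field of characteristic zero. If $f\in K$ is a sum of squares, its \textsf{length} is the least number of squares with sum~$f$. The \textsf{Pythagoras number} $p(K)$ is the supremum of these lengths. The field $K$ is \textsf{formally real} if $-1$ is not a sum of squares. Otherwise it is \textsf{nonreal}, and the length of $-1$ is its \textsf{level} $s(K)$. The level is always a power of~$2$ \cite{Pf1}.

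Let $R$ be a real closed field, for example $R=\R$. By Artin's solution of Hilbert's 17th problem, the sums of squares in $R(t_1,\ldots,t_N)$ are the nonnegative functions. For $N\ge2$,
\begin{equation}\label{eq:classical}
N+2\ \le\ p\big(R(t_1,\ldots,t_N)\big)\ \le\ 2^N.
\end{equation}
The upper bound is due to Pfister \cite{Pf2}, who asked for the exact value \cite{Pf3}; see also \cite[Chapter~7]{Pf4}. The lower bound comes from two results. Cassels, Ellison, and Pfister \cite{CEP} showed that the Motzkin polynomial in two variables has length~$4$. Cassels \cite{Ca} showed that adding the square of a new variable raises the length by one. Colliot-Th\'el\`ene \cite{CT1} later obtained the case $N=2$ from the Noether--Lefschetz theorem.

To our knowledge, the lower bound in (\ref{eq:classical}) has not been improved for any $N$ since \cite{CEP}. In particular, it has been open whether the Pythagoras number is simply $N+2$. Later progress concerns upper bounds. Benoist \cite{Be} improved Pfister's bound for polynomials of low degree, Wu \cite{Wu} bounded the levels of certain varieties without real points, and Beraldo \cite{Ber} proved Lang's $C_r$ conjecture for nonreal function fields over~$\R$.

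\subsection{Pythagoras numbers}\label{subs:pyth}

We show that $N+2$ is not the right value for any $N\ge4$.

\begin{theorem}\label{thm:pyth}
If $k$ is a formally real field and $N\ge2$, then
$$p\big(k(t_1,\ldots,t_N)\big)\ \ge\ N+2^{\lfloor\log_2N\rfloor}.$$
\end{theorem}

This theorem is proved in Section~\ref{subs:deduce}. The new bound exceeds $3N/2$ and equals $2N$ when $N$ is a power of~$2$. Its first values are as follows.
$$\begin{array}{c|ccccccccc}
N&2&3&4&5&6&7&8&16&32\\ \hline
N+2&4&5&6&7&8&9&10&18&34\\
\textnormal{Theorem~\ref{thm:pyth}}&4&5&8&9&10&11&16&32&64
\end{array}$$
We do not determine the exact value of the Pythagoras number for any $N\ge3$, and we do not improve the bound for $N=3$; see Remark~\ref{rmk:limit}.

\subsection{Levels}\label{subs:levels}

Let $n\ge2$. Denote by $x_0,\ldots,x_n$ the homogeneous coordinates on $\P^n$ and set
\begin{equation}\label{eq:notation}
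t_i=\frac{x_i}{x_0},\qquad q=x_0^2+\ldots+x_n^2,\qquad s_i=\frac{x_i^2}{q},\qquad \la(s)=\frac{s}{1+s^2}.
\end{equation}
Our example is the function
\begin{equation}\label{eq:f}
f_n=3\sum_{i=0}^n\la(s_i)-1=3\sum_{i=0}^n\frac{x_i^2\,q}{q^2+x_i^4}-1\ \in\ \Q(t_1,\ldots,t_n).
\end{equation}
Since $s_0+\ldots+s_n=1$,
$$f_n=\sum_{i=0}^n s_i\,\frac{1+(1-s_i)(1+s_i)}{1+s_i^2}.$$
Each $s_i$ and each $1-s_i$ is a sum of squares in $\Q(t_1,\ldots,t_n)$, and so $f_n$ is one as well.

\begin{theorem}\label{thm:level}
Let $R$ be a real closed field and let $n\ge2$ be a power of~$2$. The nonreal field
$$F_n=R(t_1,\ldots,t_n)\big(\sqrt{-f_n}\,\big)$$
has level at least $2n$. In particular, $f_n$ is not a sum of $2n-1$ squares in $R(t_1,\ldots,t_n)$.
\end{theorem}

We prove this theorem in Section~\ref{sec:proof}. A nonreal function field of transcendence degree $N$ over $R$ has level at most $2^N$ \cite{Pf2}. The examples behind (\ref{eq:classical}) reach level $2^m$ in transcendence degree $2^m-2$. Theorem~\ref{thm:level} reaches it in transcendence degree $2^{m-1}$.

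\begin{corollary}\label{crl:fields}
Let $R$ be a real closed field, $N\ge2$, and $n=2^{\lfloor\log_2N\rfloor}$.
\begin{enumerate}[leftmargin=*]
\item There is a nonreal function field of transcendence degree $N$ over $R$ whose level is at least $2n>N$.
\item Every formally real function field $K$ of transcendence degree $N$ over $R$ satisfies $p(K)\ge N+n$.
\end{enumerate}
\end{corollary}

\subsection{$\eta$-curves and quadrics}\label{subs:idea}

We view a real variety as a complex variety with an anti-holomorphic involution~$\phi$. There are two real structures on $\P^1$. One of them, $\tau$, fixes a circle. The other, $\eta$, has no fixed points, and $(\P^1,\eta)$ is the conic $x_0^2+x_1^2+x_2^2=0$.

Farajzadeh Tehrani \cite{FT} counts real rational curves by including those of type $\eta$ alongside those of type~$\tau$. The two types meet along a wall consisting of pairs of conjugate complex curves. The local model of the wall is
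\begin{equation}\label{eq:wall}
z_+z_-=\ep,\qquad \phi(z_+,z_-)=(\bar z_-,\bar z_+),
\end{equation}
with the $\eta$-side given by $\ep<0$; see \cite[Section~3]{FT}. The absence of fixed points also constrains degrees: a real map from $(\P^1,\eta)$ to itself has odd degree \cite[Lemma~1.9]{FT}.

A similar picture holds for the quadric
$$Q=\{q=0\}\subset\P^n.$$
It has no real points, and it is the $\eta$-side smoothing of a pair of conjugate hyperplanes. Following it to the wall gives the next statement. The degree of a morphism to $Q$ means the number of complex points over a general point of~$Q$.

\begin{proposition}\label{prp:degree}
Let $n\ge2$ be a power of~$2$ and let $B$ be a reduced projective real variety of pure dimension $n-1$. The degrees of any two real morphisms $B\to Q$ have the same parity.
\end{proposition}

This proposition is not new. It is a case of Rost's degree formula \cite{Me}, and is closely related to Hoffmann's theorem \cite{Ho}. We give a direct proof by way of (\ref{eq:wall}) in Section~\ref{sec:eta}.

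The field $F_n$ is the function field of the double cover
\begin{equation}\label{eq:cover}
y^2=1-3\sum_{i=0}^n\la(s_i)
\end{equation}
of $\P^n$. This cover splits over $Q$, and so it contains a copy of $Q$ on which $y=1$. If $s(F_n)\le n$, the cover also maps to $Q$. The fiber over a pair of conjugate points is a pair of conjugate complex curves. By Proposition~\ref{prp:degree}, each of them meets a certain divisor, which contains the copy of $Q$, an odd number of times. This turns the real question into one about complex curves, which is answered by the next statement.

\begin{proposition}\label{prp:parity}
Let $C$ be a smooth connected projective complex curve. Suppose that $y,s_0,\ldots,s_n\in\C(C)$ satisfy (\ref{eq:cover}), that $s_i\ne0$ and $1+s_i^2\neq0$ for all $i$, and that each ratio $s_i/s_0$ is a square in $\C(C)$. Then
\begin{equation}\label{eq:count}
\sum_{P\in C,\ y(P)=1}\ord_P(s_0)\ \in\ 2\Z.
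\end{equation}
\end{proposition}

We prove this proposition in Section~\ref{sec:parity}. The coefficient $3$ in (\ref{eq:f}) is used twice. It is large in $\R$, which makes $f_n$ positive. It is small $3$-adically, which makes the cover (\ref{eq:cover}) degenerate into the two sheets $y=\pm1$.

For $n=2$, the plan of producing an unexpected curve on the double cover is that of \cite{CT1}. Restricting curves by reduction modulo a prime is a method of Hassett--Tschinkel and Totaro \cite{To}. The norm argument in Section~\ref{sec:parity} is related to the method of Gabber used in \cite{BO,CT2}. What is new here is the function $f_n$, Proposition~\ref{prp:parity}, and its combination with Proposition~\ref{prp:degree}.

\subsection{Outline}

Section~\ref{sec:eta} attaches a mod~$2$ number to each real variety without fixed points and computes it for~$Q$. Section~\ref{sec:parity} concerns complex curves only and is independent of Section~\ref{sec:eta}. The two are combined in Section~\ref{sec:proof}. Theorem~\ref{thm:pyth} and Corollary~\ref{crl:fields} are deduced in Section~\ref{sec:appl}.

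\section{Real varieties without fixed points}\label{sec:eta}

Throughout this section, homology and cohomology have coefficients in $\Z_2=\Z/2\Z$.

\subsection{$\eta$-numbers}\label{subs:etanum}

If an involution $\phi$ acts freely on a space $B$, we denote by $\om\in H^1(B/\phi)$ the class of the double cover $B\to B/\phi$. This class is compatible with pull-back by equivariant maps.

\begin{definition}\label{dfn:eta}
Let $B$ be a smooth projective real variety of pure dimension $d$ without real points. The \textsf{$\eta$-number} of $B$ is
$$\eta(B)=\big\langle\om^{2d},[B/\phi]\big\rangle\in\Z_2.$$
\end{definition}

For example, $(\P^1,\eta)$ has quotient $\R\P^2$ and $\eta$-number~$1$. The powers of $\om$ and their relation to sums of squares are studied in \cite{Be,BW}.

\begin{lemma}\label{lmm:pullback}
Let $\psi\colon B\to Q$ be a real morphism, where $B$ is a smooth projective real variety of pure dimension $n-1$. Then $B$ has no real points and
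$$\eta(B)=\deg(\psi)\cdot\eta(Q)\in\Z_2.$$
\end{lemma}

\begin{proof}
A real point of $B$ would map to a real point of $Q$. Thus $\psi$ descends to a smooth map $B/\phi\to Q/\phi$ of closed manifolds of the same dimension, with connected target. Let $b\in Q$ be a general point. Since $\phi(b)\ne b$, the set $\psi^{-1}(b)$ maps bijectively onto the preimage of the image of $b$ in $Q/\phi$. The mod~$2$ degree of the quotient map is therefore $\deg(\psi)$. The claim follows because this map pulls $\om$ back to~$\om$.
\end{proof}

\subsection{Degeneration to a conjugate pair}\label{subs:wall}

Set
$$z_\pm=x_0\pm\fI x_1,\qquad q'=x_2^2+\ldots+x_n^2,\qquad Q_\ep=\{z_+z_-=\ep\,q'\}\subset\P^n.$$
Thus $Q_{-1}=Q$, while $Q_0$ is a pair of conjugate hyperplanes meeting along
$$\La=\{z_+=z_-=0\}\cong\P^{n-2}.$$
Transversally to $\La(\R)$, this family is the model (\ref{eq:wall}). The next proof shows that $\eta(Q)$ is determined by the fixed points that appear at $\ep=0$.

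\begin{lemma}\label{lmm:quadric}
If $n\ge2$ is a power of~$2$, then $\eta(Q)=1$.
\end{lemma}

\begin{proof}
(1) Let $\Si=\La\cap Q$. It has real dimension $2n-6$ and is empty if $n=2$. Define the neck of $Q$ by
$$M=\{x\in Q:\ |z_+|=|z_-|\}.$$
It is the zero set of the function $(|z_+|^2-|z_-|^2)/|x|^2$ on $Q$. This function changes sign under $\phi$, and so it is a section of the real line bundle over $Q/\phi$ with first Stiefel--Whitney class~$\om$. The action $(z_+,z_-)\mapsto(rz_+,r^{-1}z_-)$ of $\R^+$ preserves $Q$ and shows that the section vanishes transversally along $M\setminus\Si$. Since $\Si$ has real codimension~$4$ in $Q$, the semialgebraic cycle $M/\phi$ is Poincar\'e dual to~$\om$. Hence
\begin{equation}\label{eq:neck}
\eta(Q)=\big\langle\om^{2n-3},[M/\phi]\big\rangle.
\end{equation}

(2) As $\ep$ moves to $0$, the necks sweep out the compact semialgebraic set
$$\cN=\Big\{x\in\bigcup_{-1\le\ep\le0}Q_\ep:\ |z_+|=|z_-|\Big\}.$$
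The projection $x\mapsto[x_2,\ldots,x_n]\in\La$ is defined on all of $\cN$. Its fiber over a point of $\Si$ is that point itself. Over a point of $\La\setminus\Si$, scaled so that $q'=1$, its fiber is the disk
\begin{equation}\label{eq:disk}
\{z_-=-\bar z_+,\ |z_+|\le1\}.
\end{equation}
Thus $\cN\setminus\Si$ is a disk bundle over $\La\setminus\Si$ with boundary $M\setminus\Si$.

Over a real point of $\La$, the involution acts on (\ref{eq:disk}) by $z_+\mapsto-z_+$. The fixed locus of $\phi$ in $\cN$ is therefore $\La(\R)\cong\R\P^{n-2}$. The equation $z_-=-\bar z_+$ says that $x_0$ and $x_1$ are purely imaginary. It follows that the normal bundle of $\La(\R)$ in $\cN$ is the rank~$n$ bundle
$$\nu=\fI\,T\R\P^n\big|_{\La(\R)},$$
on which $\phi$ acts by $-1$.

(3) Remove from $\cN$ a small invariant open tubular neighborhood of $\La(\R)$ and divide by~$\phi$. The result is a chain in $(\P^n\setminus\R\P^n)/\phi$ with boundary $M/\phi+\P(\nu)$; the dimension of $\Si$ is too small to contribute. On $\P(\nu)$, the class $\om$ is the first Stiefel--Whitney class of the tautological line bundle. By (\ref{eq:neck}) and the projective bundle formula,
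$$\eta(Q)=\big\langle\om^{2n-3},[\P(\nu)]\big\rangle=\big\langle w(\nu)^{-1},[\R\P^{n-2}]\big\rangle.$$
Let $a$ be the generator of the cohomology ring of $\R\P^{n-2}$, so that $w(\nu)=(1+a)^{n+1}$. Since $n$ is a power of~$2$,
$$(1+a)^{2n}=1+a^{2n}=1,\qquad w(\nu)^{-1}=(1+a)^{n-1}.$$
The coefficient of $a^{n-2}$ in the last expression is $n-1$, which is odd.
\end{proof}

\begin{remark}\label{rmk:catalan}
The quotient $Q/\phi$ is the Grassmannian of planes in $\R^{n+1}$, and $\om$ is the first Stiefel--Whitney class of the tautological bundle. By Pieri's formula, $\eta(Q)$ is the parity of the Catalan number $\frac1n\binom{2n-2}{n-1}$. This number is odd exactly when $n$ is a power of~$2$, in agreement with Lemma~\ref{lmm:quadric}.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prp:degree}]
Replacing $B$ by a resolution of singularities does not change the degrees. By Lemmas~\ref{lmm:pullback} and~\ref{lmm:quadric}, both degrees are then congruent to $\eta(B)$ modulo~$2$.
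\end{proof}

\section{Proof of Proposition~\ref{prp:parity}}\label{sec:parity}

We use one property of the function $\la$ in (\ref{eq:notation}). If $v$ is any valuation and $s\ne0$, then
\begin{equation}\label{eq:lambda}
v(s)\ne0\quad\Longrightarrow\quad v\big(\la(s)\big)=|v(s)|>0.
\end{equation}
The facts about valuations used below can be found in \cite[Chapters~2, 3, 5]{EP}.

Denote the sum in (\ref{eq:count}) by~$m$. If $y$ is constant, this sum is either empty or the degree of a principal divisor, and so $m=0$. From now on we assume that $y$ is not constant. Then $K=\C(C)$ is a finite extension of $k=\C(y)$. We compute a valuation of $\Nm_{K/k}(s_0)$ in two ways.

\medskip
(1) \emph{The divisor of the norm.} Suppose $\ord_P(s_0)$ is odd. Since $s_i/s_0$ is a square, $\ord_P(s_i)$ is odd, hence nonzero, for every~$i$. By (\ref{eq:lambda}), every $\la(s_i)$ vanishes at~$P$. By (\ref{eq:cover}), $y(P)=\pm1$.

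The order of $\Nm_{K/k}(s_0)$ at a point $c\in\P^1$ is the sum of $\ord_P(s_0)$ over the points with $y(P)=c$. It is therefore even for $c\neq\pm1$ and equal to $m$ for $c=1$. Since these orders add up to zero, the order at $c=-1$ is congruent to $m$ modulo~$2$. Thus
\begin{equation}\label{eq:norm}
\Nm_{K/k}(s_0)=\Big(\frac{y-1}{y+1}\Big)^{m}h^2\qquad\hbox{for some } h\in k^*.
\end{equation}

\medskip
(2) \emph{A valuation between the two sheets.} Extend the $3$-adic valuation of $\Q$ to a valuation $v_0$ of $\C$, with value group~$\Gamma$. Order $\Gamma\times\Z$ lexicographically. Define a valuation $v$ of $k$ with this value group by
$$v\Big(\sum_jc_j(y-1)^j\Big)=\min_{c_j\neq0}\big(v_0(c_j),j\big).$$
Since $v_0(2)=0$ and $v_0(3)>0$,
\begin{equation}\label{eq:values}
v(y-1)=(0,1),\qquad v(y+1)=(0,0),\qquad v(1-y^2)=(0,1)<v(3).
\end{equation}
By (\ref{eq:norm}) and (\ref{eq:values}),
\begin{equation}\label{eq:first}
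v\big(\Nm_{K/k}(s_0)\big)\in(0,m)+2(\Gamma\times\Z).
\end{equation}

\medskip
(3) \emph{The local norms.} Let $k^h$ be the henselization of $(k,v)$; it has the same value group as~$k$. Write $K\otimes_kk^h=\prod_jK_j$ as a product of fields. The valuation of $k^h$ has a unique extension $v_j$ to each $K_j$. By (\ref{eq:cover}) and (\ref{eq:values}),
$$v_j\Big(\sum_{i=0}^n\la(s_i)\Big)=v(1-y^2)-v(3)<0.$$
Hence $v_j(\la(s_i))<0$ for some~$i$, and (\ref{eq:lambda}) gives $v_j(s_i)=0$ for this~$i$. Since $s_0/s_i$ is a square, $s_0$ is a unit times a square in~$K_j$.

The norm from $K_j$ to the henselian field $k^h$ takes units to units. Therefore $\Nm_{K_j/k^h}(s_0)$ is a unit times a square in $k^h$. Taking the product over $j$, we find that
\begin{equation}\label{eq:second}
v\big(\Nm_{K/k}(s_0)\big)\in2(\Gamma\times\Z).
\end{equation}
By (\ref{eq:first}) and (\ref{eq:second}), $m$ is even. \qed

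\section{Proof of Theorem~\ref{thm:level}}\label{sec:proof}

Let $y=\sqrt{-f_n}$. Since $-1=f_n/y^2$, the level of $F_n$ is at most the length of~$f_n$. The second claim of the theorem thus follows from the first. Since $s(F_n)$ and $n$ are powers of~$2$, it suffices to show that $-1$ is not a sum of $n$ squares in~$F_n$.

Such a representation can be written as
$$-c^2=\sum_{j=1}^n(a_j+b_jy)^2,\qquad a_j,b_j,c\in R[t_1,\ldots,t_n],\quad c\neq0.$$
Once the degrees are bounded, this is a finite system of polynomial conditions over $\Q$ on the coefficients of $a_j,b_j,c$. By the Tarski--Seidenberg principle, it has a solution over $R$ if and only if it has one over~$\R$. We may therefore assume that $R=\R$.

Suppose, for a contradiction, that $1+g_1^2+\ldots+g_n^2=0$ with $g_j\in F_n$. By resolution of singularities \cite{Hi}, there is a smooth projective real variety $X$ with function field $F_n$ on which the rational maps
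$$\pi=[x_0,\ldots,x_n]\colon X\to\P^n,\qquad \psi=[1,g_1,\ldots,g_n]\colon X\to Q,\qquad y\colon X\to\P^1$$
are morphisms.

\subsection{The divisor $B$}\label{subs:divisor}

Call a prime divisor $E$ of the real variety $X$ \textsf{odd} if $\ord_E(s_0)$ is odd. Since $s_i/s_0=t_i^2$, every $s_i$ then has odd order along~$E$. By (\ref{eq:lambda}) and (\ref{eq:cover}), $y^2=1$ on $E$. Thus $y$ is identically $1$ or identically $-1$ on~$E$. Let $B$ be the union of the odd divisors on which $y=1$.

\begin{lemma}\label{lmm:degone}
The morphism $\pi$ takes $B$ to $Q$, and $\pi|_B\colon B\to Q$ has degree~$1$.
\end{lemma}

\begin{proof}
Let $E$ be an odd divisor and choose $i$ such that $x_i$ does not vanish identically on $\pi(E)$. If $\pi(E)$ were not contained in $Q$, then $s_i=x_i^2/q$ would have order zero along $E$. This proves the first claim.

The prime divisors of $X$ that dominate $Q$ correspond to the extensions to $F_n$ of the discrete valuation $\ord_Q$ of $\R(t_1,\ldots,t_n)$. Each $s_i$ has a simple pole along $Q$, and so $-f_n$ restricts to $1$ on~$Q$. Hence $\ord_Q$ has exactly two extensions. Both are unramified with residue field $\R(Q)$, and $y$ has residue $1$ for one of them and $-1$ for the other. The two corresponding divisors are odd, since $s_0$ has order $-1$ along them. Thus exactly one component of $B$ dominates $Q$, and it does so birationally.
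\end{proof}

By Lemma~\ref{lmm:degone} and Proposition~\ref{prp:degree},
\begin{equation}\label{eq:odd}
\deg\big(\psi|_B\colon B\to Q\big)\notin2\Z.
\end{equation}
In particular, $\psi$ is surjective.

\subsection{A general fiber of $\psi$}\label{subs:fiber}

Let $D\subset X$ be the union of the zeros and poles of the functions $s_i$ and $1+s_i^2$. It contains the zeros and poles of each $t_i$ and the poles of~$y$. Let $b\in Q(\C)$ be a general point and $C=\psi^{-1}(b)$. Then $C$ is a smooth projective complex curve, possibly disconnected. Since $\dim D=\dim Q$, it meets $D$ in finitely many points. Moreover,
\begin{equation}\label{eq:BC}
B\cdot C=\deg(\psi|_B).
\end{equation}

The restrictions of $y,s_0,\ldots,s_n$ to each connected component of $C$ satisfy the hypotheses of Proposition~\ref{prp:parity}. Therefore
\begin{equation}\label{eq:even}
\sum_{P\in C,\ y(P)=1}\ord_P(s_0|_C)\ \in\ 2\Z.
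\end{equation}
On the other hand,
$$\dv(s_0)=B+B'+2B''$$
for some divisor $B''$, where $B'$ is the sum of the odd divisors on which $y=-1$. The morphism $y$ equals $1$ at every point of $B$ and $-1$ at every point of~$B'$. The sum in (\ref{eq:even}) is thus congruent to $B\cdot C$ modulo~$2$. By (\ref{eq:odd}) and (\ref{eq:BC}), it is odd. This contradiction completes the proof of Theorem~\ref{thm:level}. \qed

\section{Applications}\label{sec:appl}

\subsection{Proofs of Theorem~\ref{thm:pyth} and Corollary~\ref{crl:fields}}\label{subs:deduce}

Let $n=2^{\lfloor\log_2N\rfloor}$. We use two classical theorems; see \cite[Chapters~VII, IX]{La}.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item (Cassels) If $K$ is formally real, $f\in K$, and $f+t^2$ is a sum of $\ell+1$ squares in $K(t)$, then $f$ is a sum of $\ell$ squares in~$K$.
\item (Springer) An anisotropic quadratic form remains anisotropic over a finite extension of odd degree.
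\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:pyth}]
The function
\begin{equation}\label{eq:g}
g=f_n+t_{n+1}^2+\ldots+t_N^2
\end{equation}
is a sum of squares in $\Q(t_1,\ldots,t_N)$. Let $R$ be a real closure of $k$ with respect to some ordering. By Theorem~\ref{thm:level} and $N-n$ applications of Cassels' theorem, the length of $g$ in $R(t_1,\ldots,t_N)$ is at least $2n+(N-n)=N+n$. Its length in the subfield $k(t_1,\ldots,t_N)$ is no smaller.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{crl:fields}]
(1) A purely transcendental extension does not change the level. Thus the field $F_n(t_{n+1},\ldots,t_N)$ has level at least~$2n$.

(2) We use the standard reduction to a rational subfield. By the Artin--Lang theorem, $K$ has a projective model $V\subset\P^m_R$ with a smooth $R$-point~$P$. Let $d$ be the degree of~$V$. A general linear projection $V\to\P^N$ has degree~$d$. The hyperplanes through $P$ define a base point free linear system on the blow-up of $V$ at $P$, with top self-intersection $d-1$. Thus $N+1$ general members of this system define a morphism to $\P^N$ of degree $d-1$.

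One of these two degrees is odd, and so $K$ is an extension of odd degree of a subfield $R(t_1,\ldots,t_N)$. By Springer's theorem, the function (\ref{eq:g}) has the same length in $K$ as in this subfield.
\end{proof}

\subsection{Examples and remarks}\label{subs:remarks}

\begin{example}\label{eg:two}
For $n=2$, the quadric $Q$ is $(\P^1,\eta)$. The divisor $B$ consists of one $\eta$-curve and of curves lying over points of $Q$, which come in conjugate pairs. In this case, (\ref{eq:odd}) follows directly from \cite[Lemma~1.9]{FT}. We obtain a proof of the equality $p(\R(t_1,t_2))=4$ in which the lower bound uses neither ranks of elliptic curves nor Hodge theory.
\end{example}

\begin{example}\label{eg:four}
For $n=4$, multiplying (\ref{eq:f}) by the square of $\prod_i(q^2+x_i^4)$ gives a nonnegative form of degree $40$ in five variables with integer coefficients. By Theorem~\ref{thm:level}, it is not a sum of seven squares of real rational functions. Together with Pfister's bound, this gives
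$$8\le p\big(\R(t_1,t_2,t_3,t_4)\big)\le16.$$
\end{example}

\begin{remark}\label{rmk:limit}
The obstruction in Section~\ref{sec:proof} is a fiber of positive dimension of a map to the quadric $Q$. It is available only if the source has dimension greater than $\dim Q=n-1$. This argument therefore cannot produce a level greater than $2N$ in transcendence degree~$N$. It leaves open whether Pfister's upper bound is attained for some $N\ge3$. In three variables, the bounds remain $5\le p(\R(t_1,t_2,t_3))\le8$.
\end{remark}

\end{document}
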